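\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{theoa}{Theorem}
\renewcommand{\thetheoa}{\Alph{theoa}}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\1{\mathbf{1}}
\def\eps{\epsilon}
\def\Rad{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Spherical sets of uniqueness of full measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 2$ we find a set $X\subset\T^d$ of measure zero, in
fact of Hausdorff dimension at most $\max\{d-1,3/2\}$, such that the
condition
\[
\lim_{R\to\infty}\sum_{|n|\leq R}c_ne^{in\cdot x}=0,\qquad x\in X,
\]
forces all the coefficients $c_n$ to vanish. Thus a set of uniqueness
for spherical convergence may have positive, and even full, measure.
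In dimension one this is impossible.

\medskip\noindent
\textbf{Keywords:} multiple trigonometric series $\cdot$ spherical
convergence $\cdot$ sets of uniqueness

\noindent
\textbf{Mathematics Subject Classification:} 42B05 $\cdot$ 42A63
\end{abstract}

\maketitle

\section{INTRODUCTION. RESULTS.}

\subsection{}
Take a trigonometric series on the torus $\T^d=\R^d/(2\pi\Z)^d$,
\begin{equation}\label{series}
\sum_{n\in\Z^d}c_ne^{in\cdot x},
\end{equation}
with arbitrary complex coefficients, and form its spherical partial
sums
\[
S_R(x)=\sum_{|n|\leq R}c_ne^{in\cdot x}.
\]
For $d=1$ Cantor showed that an everywhere convergent series is
determined by its sum. For $d=2$ the same follows from the work of
Shapiro~\cite{sh1} and Cooke~\cite{cooke}. The general case is due to
Bourgain~\cite{bou}, see also~\cite{aw2}:

\begin{theoa}\label{thA}
If $S_R(x)\to0$ as $R\to\infty$ for every $x\in\T^d$, then $c_n=0$ for
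all $n$.
\end{theoa}

We are interested in how many points can be left out of this
hypothesis.

\subsection{}
The relevant notion is classical.

\begin{defn}
A set $E\subset\T^d$ is a set of uniqueness, or a $U$-set, if the only
series \eqref{series} with $S_R(x)\to0$ for every $x\notin E$ is the
zero series.
\end{defn}

On the circle a measurable $U$-set has measure zero
(see~\cite{zyg}, Chapter IX). The reason is Riemann's localization
principle: the Fourier series of the indicator of a compact set
converges to zero at every point outside that set.

For $d\geq2$ spherical sums are not localized, and this argument breaks
down. The question is whether its conclusion survives: must a
measurable $U$-set have measure zero? To our knowledge it goes back to
Zygmund and has remained open; see~\cite{aw1},~\cite{aw3} for the
background. The examples obtained so far are null sets. Ash and
Wang~\cite{aw3} proved that countable sets and $H^{(J)}$-sets are
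$U$-sets in every dimension, extending the planar results of
Shapiro~\cite{sh2}. They also showed that if convergence is replaced by
Abel summability, under a growth restriction on the coefficients, then
sets of uniqueness do have measure zero.

\subsection{}
For convergence the answer turns out to be negative.

\begin{theo}\label{th1}
For every $d\geq2$ the torus $\T^d$ contains a $U$-set of full measure.
\end{theo}

A subset of a $U$-set is a $U$-set, so there are also compact $U$-sets
whose complement has arbitrarily small measure. Our construction gives
more, namely a bound on the Hausdorff dimension of the set where
convergence is tested:

\begin{theo}\label{th2}
For every $d\geq2$ there is a $G_\delta$ set $X\subset\T^d$ with
\begin{equation}\label{dim}
\dim X\leq\max\{d-1,\,3/2\},
\end{equation}
such that a series \eqref{series} with $S_R(x)\to0$ for every $x\in X$
is the zero series.
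\end{theo}

No condition is imposed on the coefficients. Theorem~\ref{th2} contains
Theorem~\ref{thA}, and the latter is not used in the proof.

The construction adapts a Menshov-type device which Nitzan-Hahamov and
Olevskii~\cite{no} applied to families of translates. They take a
polynomial $A$ with no constant term, close to $1$ outside a small set,
and multiply by its compressed copies $A(rx)$. A given function is then
reproduced, outside a small set, by an expansion with very small
coefficients. We compress along the radius instead, multiplying by
$A(N|x-a|)$, and expand in spherical Dirichlet kernels centered at $a$.
Because spheres are curved, the coefficients of this expansion have
small total mass when $N$ is large.

Three other ideas are borrowed. In the radial variable, our argument is
a version of Zygmund's construction of sets of uniqueness of positive
measure for series with prescribed decay of coefficients (\cite{zyg},
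Chapter IX), which was extended to full measure by Kahane and
Katznelson~\cite{kk}. In our setting the decay need not be assumed. It
comes from the link between convergence at a point and regularity of
the spherical means about that point, familiar from the work of
Pinsky~\cite{pin}. Finally, Lemma~\ref{bounded} develops the method of
Kozma and Olevskii~\cite{ko}, who compare, on the circle, the $L^2$
norms of two partial sums of different orders.

Two complements are given at the end of the paper. Localization fails
for every nonzero distribution supported off $X$
(Proposition~\ref{p1}), and no set of dimension less than $4/3$ can
play the role of $X$ (Proposition~\ref{p2}).

\section{PROOFS.}

\subsection{}
The first step is to pass from series to distributions.

Throughout, $d\geq2$. Sets, functions and distributions on $\T^d$ are
identified with periodic ones on $\R^d$. The norms $\|\cdot\|_p$ refer
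to the normalized measure on $\T^d$. We put
\[
S^*(x)=\sup_{R\geq0}|S_R(x)|.
\]
This function is finite at every point of convergence, and the sets
$\{S^*\leq M\}$ are closed. For a distribution $T$ on $\T^d$, the
symbols $c_n$, $S_R$, $S^*$ refer to its Fourier series.

We use the Cantor--Lebesgue theorem of Connes~\cite{con} (see
also~\cite{bou},~\cite{aw2}):

\begin{theoa}\label{thB}
Let $u_k(x)=\sum_{|n|^2=k}a_ne^{in\cdot x}$, $k=1,2,\ldots$. If
$u_k(x)\to0$ at every point of some ball, then $\|u_k\|_2\to0$.
\end{theoa}

It reduces Theorem~\ref{th2} to the next statement.

\begin{theo}\label{th3}
There is a dense $G_\delta$ set $X\subset\T^d$, satisfying \eqref{dim},
with the following property. If $T$ is a real distribution such that
\begin{equation}\label{growth}
\sum_{|n|\leq R}|c_n|^2=O(R^2),\qquad R\to\infty,
\end{equation}
and $S_R(x)\to0$ for every $x\in X$, then $T=0$.
\end{theo}

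To see this, let a series \eqref{series} converge to zero on $X$. The
real and imaginary parts of $S_R$ are again spherical sums of
trigonometric series, so we may suppose that $S_R$ is real. The closed
sets $\{S^*\leq M\}$, $M=1,2,\ldots$, cover a dense $G_\delta$ set. By
Baire's theorem one of them contains a ball, and on this ball the
functions $u_k=\sum_{|n|^2=k}c_ne^{in\cdot x}$ are uniformly bounded.
Theorem~\ref{thB} gives $\eps_k\|u_k\|_2\to0$ for every sequence
$\eps_k\to0$. Hence the norms $\|u_k\|_2$ are bounded, and
\eqref{growth} follows. So \eqref{series} is the Fourier series of a
distribution to which Theorem~\ref{th3} applies.

\subsection{}
The set $X$ will be built from the supports of certain radial measures,
which we now construct.

Let $\Rad$ be the class of radial functions in $C_c^\infty(\R^d)$. For
$\eta\in\Rad$ and $t>0$ write $\eta_t(x)=t^{-d}\eta(x/t)$,
\[
\hat\eta(\xi)=\int_{\R^d}\eta(x)e^{-i\xi\cdot x}dx=m_\eta(|\xi|),
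\qquad
V(\eta)=\int_0^\infty|m_\eta'(R)|\,dR.
\]
Since $m_\eta$ vanishes at infinity, we have
\begin{equation}\label{V}
\sup|m_\eta|\leq V(\eta),\qquad V(\eta_t)=V(\eta),\qquad
V(\eta*\tilde\eta)\leq2V(\eta)V(\tilde\eta).
\end{equation}

Fix a non-negative $\varphi\in\Rad$, supported in the unit ball, with
$\int\varphi=1$ and $\hat\varphi\geq0$ (a convolution square will do).
Then
\begin{equation}\label{half}
\hat\varphi(\xi)\geq\cos1>1/2,\qquad|\xi|\leq1.
\end{equation}
Unless other parameters are indicated, $C$ denotes constants which
depend only on $d$ and on fixed auxiliary functions such as $\varphi$.
We also set
\[
\gamma=\frac{d-1}{2},\qquad\sigma_0=\max\{0,1-\gamma\},
\]
so that $\sigma_0<1$ and the right side of \eqref{dim} equals
$d-1+\sigma_0$.

\begin{lem}\label{means}
Let $T$ be a distribution on $\T^d$, $\eta\in\Rad$, and
$S^*(x)<\infty$. Then

$(i)$ $|T*\eta(x)|\leq V(\eta)S^*(x)$;

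$(ii)$ if $S_R(x)\to0$, then $T*\eta_t(x)\to0$ as $t\to0$.
\end{lem}

\begin{proof}
The coefficients $c_n$ grow at most polynomially, while $m_\eta'$
decreases rapidly. So Fubini's theorem gives
\[
T*\eta_t(x)=\sum_nc_nm_\eta(t|n|)e^{in\cdot x}
=-\int_0^\infty S_{R/t}(x)\,m_\eta'(R)\,dR.
\]
Taking $t=1$ we get $(i)$, and $(ii)$ follows by dominated convergence.
\end{proof}

The curvature of the sphere enters through the next estimate.

\begin{lem}\label{osc}
If $\Psi\in\Rad$ is supported in $\{1/2<|x|<1\}$, then
\[
V\big(\Psi(x)e^{iN|x|}\big)\leq C(\Psi)|N|^{-\gamma},
\qquad N\in\R,\ |N|\geq1.
\]
\end{lem}

\begin{proof}
Let $\omega(u)=\int_{S^{d-1}}e^{-iu\vartheta_1}d\vartheta$. By the
classical asymptotics of Bessel functions (see~\cite{st}, Chapter
VIII), each of $\omega$ and $\omega'$ can be written for $u\geq0$ as
\begin{equation}\label{bessel}
a_+(u)e^{iu}+a_-(u)e^{-iu},\qquad
|a_\pm^{(j)}(u)|\leq C(j)(1+u)^{-\gamma-j}\quad(j\geq0).
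\end{equation}
Put $\Psi(x)=\psi(|x|)$ and $\eta(x)=\Psi(x)e^{iN|x|}$. In polar
coordinates
\[
m_\eta(R)=\int\psi(\rho)e^{iN\rho}\omega(R\rho)\rho^{d-1}d\rho.
\]
With the amplitudes $a_\pm$ of $\omega'$, this gives
\[
m_\eta'(R)=\sum_\pm\int\psi(\rho)\rho^d\,a_\pm(R\rho)\,
e^{i(N\pm R)\rho}d\rho.
\]
For $1/2\leq\rho\leq1$, the function $a_\pm(R\rho)$ and each of its
derivatives in $\rho$ are $O((1+R)^{-\gamma})$. Fix an integer
$L\geq\gamma+2$. Integrating by parts $L$ times, and then using
$|N|\leq(1+R)(1+|R-|N||)$, we obtain
\[
|m_\eta'(R)|\leq\frac{C(\Psi)}{(1+R)^{\gamma}(1+|R-|N||)^{L}}
\leq\frac{C(\Psi)|N|^{-\gamma}}{(1+|R-|N||)^{2}}.
\]
It remains to integrate in $R$.
\end{proof}

\begin{lem}\label{step}
Let $\Psi\geq0$ be as in Lemma~\ref{osc}, $\sigma_0<\sigma<1$ and
$\eps>0$. There are a non-negative $\widetilde\Psi\in\Rad$ and a number
$0<\ell<\eps$ such that

$(i)$ $\supp\widetilde\Psi\subset\supp\Psi$ and
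$V(\Psi-\widetilde\Psi)<\eps$;

$(ii)$ $\supp\widetilde\Psi$ is covered by at most
$C\ell^{-(d-1+\sigma)}$ balls of radius $\ell$.
\end{lem}

\begin{proof}
Fix a non-negative $h\in C_c^\infty(-1,1)$ with $\int h=2\pi$. For
$0<\delta<1$ let $A$ be the $2\pi$-periodic function given by
\[
A(u)=1-\delta^{-1}h(u/\delta),\qquad|u|\leq\pi.
\]
Then $A\leq1$, and $A=1$ outside the $\delta$-neighborhood of $2\pi\Z$.
Its Fourier coefficients satisfy $\hat A(0)=0$ and
$|\hat A(k)|\leq C\min\{1,(\delta|k|)^{-1}\}$.

Choose $\beta$ with $1-\sigma<\beta<1-\sigma_0=\min\{1,\gamma\}$.
Splitting the sum at $|k|=1/\delta$, we get
\[
\sum_{k\neq0}|\hat A(k)|\,|k|^{-\beta}\leq C(\beta)\delta^{\beta-1}.
\]
For a large integer $N$ take $\ell=N^{-1/\sigma}$ and $\delta=N\ell<1$,
and define
\[
\widetilde\Psi(x)=\Psi(x)-\Psi(x)A(N|x|).
\]
This is a non-negative function in $\Rad$, supported in $\supp\Psi$.
Expand $A$ in its absolutely convergent Fourier series and apply
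Lemma~\ref{osc} to each term:
\begin{align*}
V(\Psi-\widetilde\Psi)
&\leq C(\Psi)\sum_{k\neq0}|\hat A(k)|\,|kN|^{-\beta}\\
&\leq C(\Psi,\beta)N^{-\beta}\delta^{\beta-1}
=C(\Psi,\beta)N^{(1-\beta)/\sigma-1}.
\end{align*}
The last exponent is negative, so for large $N$ we have $(i)$ and
$\ell<\eps$.

On $\supp\widetilde\Psi$ the number $|x|$ is less than $1$ and lies
within $\ell$ of $(2\pi/N)\Z$. Hence this support is contained in the
$\ell$-neighborhoods of at most $N=\ell^{-\sigma}$ spheres of radius at
most $2$. Each neighborhood is covered by $C\ell^{1-d}$ balls of radius
$\ell$, which proves $(ii)$.
\end{proof}

From now on $\Psi$ is a fixed non-negative function as in
Lemma~\ref{osc}, with $\int\Psi=1$.

\begin{lem}\label{measure}
For every $\eps>0$ there are a compact subset $F$ of the unit ball,
with $\dim F\leq d-1+\sigma_0$, and a finite positive measure $\mu$ on
$F$, such that
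\begin{equation}\label{key}
\Big|\int(T*\varphi_r)(a+ty)\,d\mu(y)-T*\varphi_r*\Psi_t(a)\Big|
\leq2\eps V(\varphi)S^*(a)
\end{equation}
for every distribution $T$ on $\T^d$, every point $a$ and all $r,t>0$.
\end{lem}

\begin{proof}
Take numbers $\sigma_k\in(\sigma_0,1)$, $k\geq1$, tending to
$\sigma_0$. Put $\Psi^{(0)}=\Psi$, and obtain $\Psi^{(k)}$ and $\ell_k$
by applying Lemma~\ref{step} to $\Psi^{(k-1)}$, $\sigma_k$ and
$2^{-k}\eps$. The supports decrease; let $F$ be their intersection. If
$s>d-1+\sigma_0$, then $\ell_k^{\,s-(d-1+\sigma_k)}\to0$, so the
coverings in Lemma~\ref{step}$(ii)$ give the bound on $\dim F$.

For all $k$ we have $V(\Psi^{(k)}-\Psi)<\eps$. In particular
$\int\Psi^{(k)}<1+\eps$, by \eqref{V}. Hence a subsequence of the
positive measures $\Psi^{(k)}(y)\,dy$ converges weakly to a measure
$\mu$, which is carried by $F$.

With $\Psi^{(k)}(y)\,dy$ in place of $\mu$, the left side of
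\eqref{key} equals
\[
\big|T*\big(\varphi_r*(\Psi^{(k)}-\Psi)_t\big)(a)\big|.
\]
By Lemma~\ref{means}$(i)$ and \eqref{V}, this is at most
$2\eps V(\varphi)S^*(a)$. Since $T*\varphi_r$ is continuous, we can
pass to the limit.
\end{proof}

\subsection{}
To let $r\to0$ in \eqref{key} we shall need a uniform bound for
$T*\varphi_r$. It is supplied by the next two lemmas.

For $0<t\leq1$ and a continuous function $g$ on $\T^d$, put
\[
M_tg(x)=\max_{|y-x|\leq2t}|g(y)|.
\]
If $g$ is smooth, the Sobolev inequality on a ball gives, after
rescaling,
\[
M_tg(x)^2\leq C\sum_{|\alpha|\leq d}t^{2|\alpha|-d}
\int_{|y-x|\leq2t}|\partial^\alpha g(y)|^2dy.
\]
Integration in $x$ yields
\begin{equation}\label{sob}
\|M_tg\|_2^2\leq C\sum_n(1+t|n|)^{2d}|\hat g(n)|^2.
\end{equation}
To allow for two more derivatives, we use the norm
\[
\|g\|_{(t)}=\Big(\sum_n(1+t|n|)^{2d+4}|\hat g(n)|^2\Big)^{1/2}.
\]

\begin{lem}\label{thin}
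Let $f$ be a real smooth function and $w$ a continuous function on
$\T^d$, with $|f|\leq w$ on a closed set $Z$. Let $t,\theta\in(0,1]$,
and let $Z'$ be the closed $\theta t$-neighborhood of $Z$. Then
\[
\|f\1_{Z'}\|_2\leq C\big(\|M_tw\|_2+\theta^{3/2}\|f\|_{(t)}\big).
\]
\end{lem}

\begin{proof}
Fix $x\in\R^d$, and let $Q$ and $2Q$ be the closed balls with center
$x$ and radii $t$ and $2t$. Denote
\[
v=M_tw(x),\qquad G=M_t\big(t|\nabla f|+t^2|\nabla^2f|\big)(x),\qquad
\lambda=v+\theta G.
\]
Each $y\in Z'\cap Q$ lies within $\theta t$ of a point $z\in Z\cap2Q$,
and $|f(z)|\leq v$. Taylor's formula at $y$, of first and of second
order, gives
\begin{equation}\label{taylor}
|f(y)|\leq\lambda,\qquad
|f(y)|\leq v+\theta t|\nabla f(y)|+\theta^2G.
\end{equation}

We estimate the gradient by a standard truncation. Suppose that
$\lambda>0$. Let $\tau$ be a smooth non-decreasing function on $\R$
with $\tau(u)=u$ for $|u|\leq\lambda$ and $|\tau|\leq2\lambda$. Let
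$0\leq\zeta\leq1$ be a smooth function supported in $2Q$, equal to $1$
on $Q$, with $|\nabla\zeta|\leq C/t$. By the first inequality in
\eqref{taylor},
\[
\int_{Z'\cap Q}|\nabla f|^2\leq\int\zeta\,\tau'(f)|\nabla f|^2
=-\int\tau(f)\,\mathrm{div}(\zeta\nabla f)\leq C\lambda Gt^{d-2}.
\]
If $\lambda=0$, then $G=0$ and the resulting bound is trivial. Now the
second inequality in \eqref{taylor} implies
\[
t^{-d}\int_{Z'\cap Q}f^2\leq C(v^2+\theta^2\lambda G+\theta^4G^2)
\leq C(v^2+\theta^3G^2),
\]
where we used $\theta^2vG\leq v^2+\theta^4G^2$.

Integrate this over $x\in\T^d$. The left side becomes a fixed multiple
of $\|f\1_{Z'}\|_2^2$. On the right, $\|G\|_2\leq C\|f\|_{(t)}$ by
\eqref{sob}, applied to the first and second derivatives of $f$.
\end{proof}

\begin{lem}\label{bounded}
Let $T$ be a real distribution satisfying \eqref{growth}, and let $B$
be an open ball in $\T^d$. If $S^*\leq M$ on $B\cap\supp T$, then $T$
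coincides in $B$ with a function bounded by $MV(\varphi)$.
\end{lem}

\begin{proof}
It suffices to show that $T$ is locally square integrable in $B$.
Indeed, then $T*\varphi_t\to T$ almost everywhere in $B$. So
$|T|\leq MV(\varphi)$ almost everywhere on $B\cap\supp T$, by
Lemma~\ref{means}$(i)$, and $T$ vanishes on the rest of $B$.

Take a real $\chi\in C^\infty(\T^d)$ supported in $B$, and set
\[
U=\chi T,\qquad Z=\supp U,\qquad
b(R)=\Big(\sum_{|n|\leq R}|\hat U(n)|^2\Big)^{1/2}.
\]
We have to prove that $b$ is bounded. The constants $C_1,C_2,C_3$ below
may depend on $T$, $\chi$ and $M$. Since
$\hat U(n)=\sum_k\hat\chi(k)c_{n-k}$ and $\hat\chi$ decreases rapidly,
Minkowski's inequality and \eqref{growth} give
\begin{equation}\label{blin}
b(R)\leq C_1R,\qquad R\geq1.
\end{equation}

First we estimate $U*\varphi_t$ on $Z$, for $0<t\leq1$. Write
\[
g:=U*\varphi_t-\chi\cdot(T*\varphi_t)
=\sum_k\hat\chi(k)e^{ik\cdot x}g_k(x),
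\]
where
\[
g_k(x)=\sum_nc_n\big[\hat\varphi(t(n+k))-\hat\varphi(tn)\big]
e^{in\cdot x}.
\]
As $|\nabla\hat\varphi(\xi)|\leq C(1+|\xi|)^{-d-2}$, the expression in
brackets is at most $Ct(1+|k|)^{d+3}(1+t|n|)^{-d-2}$ in modulus. So by
\eqref{sob} and \eqref{growth},
\[
\|M_tg_k\|_2^2\leq Ct^2(1+|k|)^{2d+6}\sum_n\frac{|c_n|^2}{(1+t|n|)^4}
\leq C_2(1+|k|)^{2d+6}.
\]
Summing over $k$, we see that $\|M_tg\|_2$ is bounded independently of
$t$. Put $w=\|\chi\|_\infty MV(\varphi)+|g|$. Since
$Z\subset B\cap\supp T$, Lemma~\ref{means}$(i)$ shows that
\begin{equation}\label{onZ}
|U*\varphi_t|\leq w\ \text{ on }Z,\qquad\|M_tw\|_2\leq C_3,
\end{equation}
where $C_3$ does not depend on $t$.

Next we select the scale. Take any $R_0\geq1$ with $b(R_0)>0$. By
\eqref{blin}, the supremum of $b(R)/R$ over $R\geq R_0$ is finite.
Choose $R\geq R_0$ at which this ratio is at least half the supremum.
Then
\[
b(R')\leq2b(R)\,R'/R,\qquad R'\geq R.
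\]
Let $t=1/R$. For every $0<\theta\leq1$, a dyadic decomposition and the
rapid decay of $\hat\varphi$ give
\begin{equation}\label{scale}
\|U*\varphi_{\theta t}\|_{(\theta t)}^2
\leq C\sum_{j\geq0}2^{-4j}\,b(2^jR/\theta)^2
\leq C\theta^{-2}b(R)^2.
\end{equation}

Finally, consider the scalar product in $L^2(\T^d)$ of $f=U*\varphi_t$
and $U*\varphi_{\theta t}$. Since $\hat\varphi\geq0$, we get from
\eqref{half}
\[
\langle f,U*\varphi_{\theta t}\rangle
=\sum_n|\hat U(n)|^2\hat\varphi(tn)\hat\varphi(\theta tn)
\geq\tfrac14b(R)^2.
\]
On the other hand, $U*\varphi_{\theta t}$ vanishes outside the closed
$\theta t$-neighborhood $Z'$ of $Z$. We apply Lemma~\ref{thin} together
with \eqref{onZ}, and use \eqref{scale} both for the given $\theta$ and
for $\theta=1$:
\[
\tfrac14b(R)^2\leq\|U*\varphi_{\theta t}\|_2\,\|f\1_{Z'}\|_2
\leq C\theta^{-1}b(R)\big(C_3+\theta^{3/2}b(R)\big).
\]
Fix $\theta$ so small that $C\theta^{1/2}\leq1/8$. It follows that
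\[
b(R_0)\leq b(R)\leq8CC_3/\theta.
\]
This bound does not depend on $R_0$, so $U\in L^2(\T^d)$.
\end{proof}

\subsection{}
We turn to the proof of Theorem~\ref{th3}.

Let $D$ be any countable dense subset of $\T^d$. For $j=1,2,\ldots$ let
$F_j$ and $\mu_j$ be given by Lemma~\ref{measure} with $\eps=1/j$.
Define
\[
X_0=D\cup\bigcup_{a\in D}\ \bigcup_{j,q=1}^\infty
\big(a+q^{-1}F_j\big)\subset\T^d.
\]
The union is countable, so $\dim X_0\leq s:=d-1+\sigma_0$. For each
$k\geq1$ cover $X_0$ by open balls whose radii satisfy
$\sum_ir_i^{s+1/k}<1/k$, and let $O_k$ be the union of these balls.
Then
\[
X=\bigcap_kO_k
\]
is a dense $G_\delta$ set which contains $X_0$ and satisfies
\eqref{dim}.

Let $T$ be as in the theorem, and suppose that $K=\supp T$ is not
empty. The complement of $X$ is a countable union of closed sets, and
$X$ is covered by the closed sets $\{S^*\leq M\}$, $M=1,2,\ldots$. By
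Baire's theorem in the compact space $K$, there is an open ball $B$
meeting $K$ for which one of the following holds:

\medskip
$(a)$ $K\cap B$ is disjoint from $X$;

$(b)$ $S^*$ is bounded on $K\cap B$.
\medskip

Let $t=1/q$ with $q$ a positive integer, and let $B_t$ be the open set
of points of $B$ at distance greater than $t$ from its complement. Fix
$a\in D\cap B_t$ and $j\geq1$. Then $\Sigma=a+tF_j$ is a compact subset
of $B\cap X$. We claim that
\begin{equation}\label{limit}
\int(T*\varphi_r)(a+ty)\,d\mu_j(y)\to0,\qquad r\to0.
\end{equation}
In case $(a)$ the set $\Sigma$ is at a positive distance from $K$, so
$T*\varphi_r$ vanishes on it for small $r$. In case $(b)$,
Lemma~\ref{bounded} shows that the functions $T*\varphi_r$ are
uniformly bounded on $\Sigma$ for small $r$. They tend to zero at every
point of $\Sigma$, by Lemma~\ref{means}$(ii)$, and \eqref{limit}
follows by bounded convergence.

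The function $T*\Psi_t$ is continuous. So letting $r\to0$ in
\eqref{key}, we obtain
\[
|T*\Psi_t(a)|\leq\frac2j\,V(\varphi)S^*(a).
\]
Here $j$ is arbitrary, and $S^*(a)<\infty$ because $a\in X$. Hence
$T*\Psi_t$ vanishes on $D\cap B_t$, and by continuity on all of $B_t$.
As $q\to\infty$, the sets $B_t$ exhaust $B$ and $T*\Psi_t\to T$ in the
sense of distributions. Therefore $T=0$ in $B$, although $B$ meets
$\supp T$. This contradiction proves Theorem~\ref{th3}, and with it
Theorems~\ref{th1} and~\ref{th2}.\qed

\subsection{}
Let us look at how these results are related to localization. The
one-dimensional argument recalled in 1.2 cannot be repaired by a better
choice of the function, even if convergence is required only on the
countable set $D$.

\begin{prop}\label{p1}
Let $T$ be any nonzero distribution on $\T^d$ whose support is disjoint
from $X$. Then its spherical partial sums are unbounded at some point
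$a\in D$, although $T$ vanishes in a neighborhood of $a$.
\end{prop}

\begin{proof}
Every ball meeting $\supp T$ falls under case $(a)$ above. In that case
we used neither \eqref{growth} nor the convergence of $S_R$, but only
the finiteness of $S^*$ on $D$.
\end{proof}

In the opposite direction, a sufficiently small set is always avoided
by the support of some function for which localization does hold.

\begin{prop}\label{p2}
If $Y\subset\T^d$ and $\dim Y<4/3$, then $\T^d\setminus Y$ is not a
$U$-set.
\end{prop}

\begin{proof}
A projection does not increase the dimension, and we may use series
which depend only on the first two variables. So assume that $d=2$.
Choose $1/2<\beta<\alpha<1$ such that $s:=2-4\alpha/3>\dim Y$. In this
proof the constants $C$ may also depend on $\alpha$, $\beta$ and the
function $\zeta$ chosen below.

Cover $Y$ by open discs whose radii satisfy $\sum r_i^s<1/10$. Let
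$0\leq\phi_i\leq1$ be a function with Lipschitz constant $1/r_i$, equal
to $1$ on the $i$-th disc and to $0$ outside the doubled disc. Put
$f=1-\sup_i\phi_i$. Then $f=1$ on a set of positive measure, and $f$
vanishes near each point of $Y$. Moreover,
\[
\|f(\cdot+h)-f\|_{4/3}^{4/3}
\leq C\sum_ir_i^2\min\{1,|h|/r_i\}^{4/3}
\leq C|h|^{4\alpha/3}\sum_ir_i^s.
\]
Take a Schwartz function $\kappa$ with $\int\kappa=1$ and $\hat\kappa$
supported in $\{|\xi|\leq1/2\}$. The polynomial $f_R=f*\kappa_{1/R}$
has bounded coefficients and spectrum in $\{|n|\leq R/2\}$, and
\begin{equation}\label{jackson}
\|f-f_R\|_{4/3}\leq CR^{-\alpha}.
\end{equation}

Fix $x\in Y$. Choose $\zeta\in C^\infty(\T^2)$ with $\zeta(0)=1$ and
$\zeta(y)f(x-y)=0$ for all $y$. Then the Fourier sum $S_R(x)$ of $f$ is
the mean value over $\T^2$ of $f(x-y)H_R(y)$, where
\[
H_R(y)=(1-\zeta(y))\sum_{|n|\leq R}e^{in\cdot y}.
\]
Since $\sum_k\hat\zeta(k)=1$, we have
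\[
\hat H_R(n)=\sum_k\hat\zeta(k)
\big(\1_{\{|n|\leq R\}}-\1_{\{|n-k|\leq R\}}\big).
\]
Only the terms with $|k|\geq||n|-R|$ contribute, so
\begin{equation}\label{shell}
|\hat H_R(n)|\leq C(1+||n|-R|)^{-3}.
\end{equation}

Let $P$ be a polynomial with coefficients bounded by $1$ and spectrum
in an annulus $\{\rho\leq|n|<\rho+1\}$, $\rho\geq1$. With $\omega$ as
in Lemma~\ref{osc}, put $W(y)=\rho\,\omega(\rho|y|)\varphi_{1/2}(y)$.
The Fourier transform
\[
\hat W(\xi)=\rho\int_{S^1}
\hat\varphi\Big(\frac{\xi-\rho\vartheta}{2}\Big)d\vartheta
\]
is non-negative, and by \eqref{half} it is at least $1$ on the annulus.
Thus the coefficients of $P$ are dominated by those of the
periodization of $(2\pi)^2W$. Applying Parseval's equality to the
squares of these two functions, and then \eqref{bessel}, we get
\[
\|P\|_4^4\leq C\int_{\R^2}|W|^4
\leq C\rho^4\int_{|y|\leq1}\frac{dy}{(1+\rho|y|)^{2}}
\leq C\rho^{4\beta}.
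\]
Splitting the spectrum of $H_R$ into such annuli and using
\eqref{shell}, we find for $R\geq1$ that
\[
\|H_R\|_4\leq C+C\sum_{\rho=1}^\infty
\frac{\rho^\beta}{(1+|\rho-R|)^{3}}\leq CR^\beta.
\]

By \eqref{shell}, the contribution of $f_R$ to $S_R(x)$ is $O(R^{-1})$.
By \eqref{jackson} and H\"older's inequality, that of $f-f_R$ is
$O(R^{\beta-\alpha})$. So the nonzero Fourier series of $f$ converges
to zero at every point of $Y$.
\end{proof}

\noindent\textbf{Remark 2.1.} In the plane, Theorem~\ref{th2} and
Proposition~\ref{p2} place the infimum of the dimensions of complements
of $U$-sets between $4/3$ and $3/2$. For $d\geq3$ they place it between
$4/3$ and $d-1$. We do not know its exact value.

\medskip
\noindent\textbf{Remark 2.2.} In the proof of Theorem~\ref{th2}, the
assumption $d\geq2$ is needed only in Lemma~\ref{step}, through the
inequality $\gamma>0$. For $d=1$, Lemma~\ref{osc} gives no decay, and
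compressing $A$ does not make $V(\Psi-\widetilde\Psi)$ small.

\end{document}
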